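\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{epigraph}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\mcal}{\mathcal}
\newcommand{\ve}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\renewcommand{\phi}{\varphi}

\title[On co-context-free groups]{On co-context-free groups and Lehnert's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F10; Secondary 20F65, 68Q45}
\keywords{Co-word problem, Context-free languages, Lehnert's conjecture, R. Thompson's group, Semilinear sets}

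\begin{document}

\begin{abstract}
We construct a finitely generated group which has context-free co-word problem but does not embed into R. Thompson's group $V$. This disproves Lehnert's conjecture. We then show that no other group can take the place of $V$: for every co-context-free group $U$, some co-context-free group fails to embed into $U$. In particular, the characterisation of the finitely generated subgroups of $V$ by context-free subgroups, due to Jaspars and to Bodart, D'Angeli, Perego and Rodaro, describes a proper subclass of the co-context-free groups.
\end{abstract}

\maketitle

\epigraph{Certainly, let us learn proving, but also let us learn guessing.}{G. P\'olya,\\ Mathematics and Plausible Reasoning}

\section{Introduction}

Call a finitely generated group \emph{co-context-free} if the words representing its non-trivial elements form a context-free language \cite{hrrt}. R. Thompson's group $V$ is co-context-free \cite{ls}, and hence so are its finitely generated subgroups. Lehnert's conjecture \cite{lehnert}, in the form given to it by Bleak, Matucci and Neunh\"offer \cite{bmn}, asserts that there are no other examples. We show that it is false.

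\begin{theorem}\label{thm:main}
There exists a co-context-free group $G$ which does not embed into $V$. Moreover, $G$ has an infinite normal elementary abelian $2$-subgroup $M$ such that $G/M$ embeds into $V$, while $M$ has finite image under every homomorphism $G \rightarrow V$.
\end{theorem}

The closest earlier results are those of Jaspars \cite[Theorems 1 and 3]{jaspars}. He proves that the context-free subgroups of a finitely generated group, in the sense of \cite{csw}, are exactly the pullbacks of the stabiliser of $0^\omega$ under homomorphisms to $V$. He deduces that such a group embeds into $V$ if and only if finitely many of its context-free subgroups have cores with trivial intersection. Bodart, D'Angeli, Perego and Rodaro \cite{bdpr} obtained this criterion independently, and used it to embed into $V$ every group then known to be co-context-free. Both papers reformulate Lehnert's conjecture as the assertion that every co-context-free group meets the criterion. Our group fails it in the following strong sense.

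\begin{theorem}\label{thm:cores}
With $G$ and $M$ as in Theorem \ref{thm:main}, the core of every context-free subgroup of $G$ contains a subgroup of finite index in $M$. In particular, $G$ is not the transition group of a finite union of context-free automata in the sense of \cite{cftr}.
\end{theorem}

One might hope to repair the conjecture by enlarging $V$. Our final result rules this out, so that no universal co-context-free group exists.

\begin{theorem}\label{thm:universal}
For every co-context-free group $U$ there exists a co-context-free group which does not embed into $U$. More generally, let $U_1, U_2, \hdots$ be groups whose co-word problems are given by a recursively enumerable sequence of context-free grammars. Then there exists a co-context-free group which embeds into none of the $U_i$.
\end{theorem}

The idea is as follows. We start from a finitely presented group $Q$ with a central involution $z$, and form the fibre product of $Q \wr \Z$ with a suitable subgroup of $V$. Recognising a non-trivial product of conjugates of $z$ appears to need two stacks, one to follow a point of the Cantor set and one to find a lamp which is lit. However, the point affects the second computation only through a finite choice at each letter. A pushdown automaton may guess these choices and never check them: since $z \neq 1$ in $Q$, no sequence of guesses makes a trivial word look non-trivial. On the other hand, an embedding into $V$ yields a homomorphism $Q \rightarrow V$ which does not kill $z$. An embedding into any given co-context-free group yields a finite certificate that $z \neq 1$. For suitable $Q$, neither exists.

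Several ingredients are adapted from earlier work. The automaton which guesses a lamp is that of Holt, Rees, R\"over and Thomas \cite{hrrt}, who also introduced semilinear sets to this subject; stratified sets were applied to groups by Brough \cite{brough}. Section \ref{sec:weights} is an analogue within $V$ of the Rips construction \cite{rips}. Its design was suggested by Matui's homological description of the abelianisations of topological full groups \cite{matui}, and it uses the classical double commutator trick. Our use of attractors follows \cite{bsd, centralizers}. The final step for Theorem \ref{thm:universal} is in the spirit of Boone and Rogers \cite{boonerogers}.

\section{Preliminaries}

Groups act on the right, and $[g, h] = g^{-1} h^{-1} g h$. For an alphabet $A$, we write $A^*$ and $A^\omega$ for the sets of finite and right-infinite words. The \emph{cone} of $\alpha \in A^*$ is $\alpha A^\omega$. The group $V$ consists of the homeomorphisms of $\{0,1\}^\omega$ which, with respect to two finite partitions into cones, act by \emph{prefix maps} $\alpha \eta \mapsto \beta \eta$. We use freely that context-free languages are effectively closed under unions, homomorphic images and preimages, and intersections with regular languages.

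\begin{definition}[Attractors]
An \emph{attractor} of $g \in V$ is a point $\alpha \beta^\omega$, with $\beta$ non-empty, such that some positive power of $g$ acts upon the cone of $\alpha$ by $\alpha \eta \mapsto \alpha \beta \eta$.
\end{definition}

Since elements of $V$ are locally prefix maps, $h \in V$ sends the attractors of $g$ to those of $h^{-1} g h$. We need two known facts about $V$. The first comes from the theory of revealing pairs; see \cite[\S 10]{brin}, \cite{salazar} and \cite{bsd}.

\begin{proposition}\label{prop:attractors}
Each $g \in V$ has finitely many attractors. Moreover, there exists $j \geq 1$ such that every point is either fixed by $g^j$ or has an attractor of $g$ in the closure of its $\langle g \rangle$-orbit.
\end{proposition}

\begin{proposition}\label{prop:bs}
If $a, b \in V$ and $b^{-1} a b = a^2$, then $a$ has finite order.
\end{proposition}

\begin{proof}
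The group $BS(1,2)$ does not embed into $V$ \cite{rover, bmn}, and $a$ has finite order in each of its proper quotients.
\end{proof}

\begin{definition}[Stratified sets]
A \emph{linear set} is a subset $v_0 + \N \Pi$ of $\N^D$, where $\Pi \subset \N^D$ is a finite set of \emph{periods}. It is \emph{stratified} if each period has at most two non-zero coordinates, and there are no indices $i_1 < i_2 < i_3 < i_4$ such that one period is supported on $\{i_1, i_3\}$ and another on $\{i_2, i_4\}$.
\end{definition}

\begin{proposition}\label{prop:ginsburg}
Let $U$ be a co-context-free group, and let $u_1, \hdots, u_D$ and $w_0, \hdots, w_D$ be words in its generators. Then
$$\mcal{T} = \{x \in \N^D : w_0 \, u_1^{x_1} \, w_1 \hdots u_D^{x_D} \, w_D \neq 1 \text{ in } U\}$$
is a finite union of stratified linear sets. Moreover, a formula of Presburger arithmetic defining $\mcal{T}$ can be computed from these words and a grammar for the co-word problem.
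\end{proposition}

\begin{proof}
Take distinct letters $a_i$ and $b_i$. Pull the co-word problem back along $a_i \mapsto u_i$, $b_i \mapsto w_i$, intersect with $b_0 a_1^* b_1 \hdots a_D^* b_D$, and erase the $b_i$. This shows that $\{a_1^{x_1} \hdots a_D^{x_D} : x \in \mcal{T}\}$ is context-free. The first assertion is now \cite[Theorem 5.4.2]{ginsburg}. The second follows from Parikh's theorem \cite{parikh}, which is effective; see also \cite{gs}.
\end{proof}

The next two definitions connect all three theorems.

\begin{definition}[Frames]
Let $t, k, m$ be elements of a group $U$. Write $m_p = t^p m t^{-p}$ for $p \in \Z$, and let $C$ be the centraliser of $\{m_p : p \in \Z\}$ in $U$. We call $(t, k, m)$ a \emph{frame} if $m^2 = 1$, the $m_p$ are pairwise distinct, and $k, m \in C$. An element $x \in U$ is \emph{absorbed} by the frame if there exist $g_1, \hdots, g_r \in C$ and signs $\ve_1, \hdots, \ve_r$ such that
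\begin{equation}\label{eq:absorbed}
x = \prod_{i = 1}^r g_i \, t^n k^{\ve_i j} t^{-n} \, g_i^{-1} \qquad \text{for all } n, j \geq 1.
\end{equation}
\end{definition}

Note that the $g_i$ and $\ve_i$ may not depend upon $n$ or $j$. Since $t$ normalises $C$, the $m_p$ all lie in $C$, and the absorbed elements form a normal subgroup of $C$.

\begin{definition}[Realisations]
A \emph{marked presentation} $\mcal{Q}$ is a finite presentation $\langle \Sigma \mid \mcal{R} \rangle$ with a distinguished generator $z \in \Sigma$, such that $\mcal{R}$ contains $z^2$ and $[z, s]$ for all $s \in \Sigma$. We write $Q$ for the group it presents. A \emph{realisation} of $\mcal{Q}$ in a group $U$ is a frame $(t, k, m)$ in $U$ together with a homomorphism $\theta$ from the free group on $\Sigma$ to $C$, such that $\theta(z) = m$ and $\theta(\rho)$ is absorbed for every $\rho \in \mcal{R}$.
\end{definition}

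A homomorphism of groups which keeps the $m_p$ distinct carries realisations to realisations. We shall prove that $\mcal{Q}$ has a realisation in some co-context-free group if and only if $z \neq 1$ in $Q$.

\section{Weighted prefix maps}\label{sec:weights}

In this section, $E$ is a group and $S$ is a non-empty finite set with a fixed-point free involution $s \mapsto \overline{s}$. We fix a map $c: S \rightarrow E$ whose image generates $E$, with $c(\overline{s}) = c(s)^{-1}$.

\begin{definition}[Weights]
Let $A = \{0, 1\} \sqcup S \sqcup \{s' : s \in S\}$. We call $\{0, 1\}$ and the sets $\{s, s'\}$ the \emph{twin pairs}. Extend $c$ to a monoid homomorphism $A^* \rightarrow E$ by setting $c(0) = c(1) = 1$ and $c(s') = c(s)$. We call $c(\alpha)$ the \emph{weight} of the word $\alpha$, and of its cone. Let
$$X = A^\omega \setminus 0 A^\omega.$$
A \emph{table} for a homeomorphism $g$ of $X$ is a finite set of \emph{rows} $(\alpha, \beta)$ such that the cones $\alpha A^\omega$ partition $X$, as do the cones $\beta A^\omega$, and $(\alpha \eta) g = \beta \eta$ for every row and every $\eta \in A^\omega$.

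Let $L$ be the set of homeomorphisms $g$ having a table in which $c(\alpha) c(\beta)^{-1}$ is the same for all rows. Denote this common value by $\phi(g)$.
\end{definition}

Replacing a row $(\alpha, \beta)$ by the rows $(\alpha a, \beta a)$ for $a \in A$ does not change $c(\alpha) c(\beta)^{-1}$. It follows that $L$ is a group and that $\phi: L \rightarrow E$ is a well-defined homomorphism. Let $N = \ker \phi$.

The group $L$ embeds into $V$: encode the letters of $A$ by a complete binary prefix code, and extend by the identity outside $X$. Observe also that $c(A^*) = E$, so every cone contains any finite number of disjoint cones of prescribed weights.

\begin{proposition}\label{prop:lifts}
For $s \in S$, the rows
$$(s0, \, \overline{s} s), \qquad (s \overline{s}, \, \overline{s} 0), \qquad (s a, \, a) \ \text{ for } a \notin \{0, \overline{s}\}, \qquad (a, \, \overline{s} a) \ \text{ for } a \notin \{0, s\},$$
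where $a$ ranges over $A$, form the table of an element $\widehat{s} \in L$ with $\phi(\widehat{s}) = c(s)$.
\end{proposition}

\begin{proof}
The first entries partition $X$, as do the second entries, and in each row $c(\alpha) c(\beta)^{-1} = c(s)$.
\end{proof}

If $\alpha$ and $\beta$ have equal weight and their cones are disjoint subsets of $X$, the \emph{transposition} $(\alpha \; \beta) \in N$ exchanges these cones by prefix maps and fixes all other points.

\begin{proposition}\label{prop:transpositions}
The group $N$ is generated by transpositions.
\end{proposition}

\begin{proof}
Let $1 \neq g \in N$. Then $g$ sends some cone $B$ to a disjoint cone by a prefix map. After multiplying $g$ by a transposition, we may suppose that it fixes $B$ pointwise. Fix a partition $\mcal{P}_0$ of $X \setminus B$ into cones. There are partitions $\mcal{P}_1$ and $\mcal{P}_2$ into cones, both refining $\mcal{P}_0$, such that $g$ sends the cones of $\mcal{P}_1$ to those of $\mcal{P}_2$ by weight-preserving prefix maps.

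Each $\mcal{P}_i$ is obtained from $\mcal{P}_0$ by a sequence of \emph{splittings}, each of which replaces a cone $\alpha A^\omega$ by the cones $\alpha a A^\omega$ for $a \in A$. In the group ring $\Z E$, let $\nu_i$ be the sum of the weights of the cones which are split, and let $\sigma = \sum_{a \in A} c(a)$. Splitting a cone of weight $q$ adds $q(\sigma - 1)$ to the sum of the weights of a partition. These sums agree for $\mcal{P}_1$ and $\mcal{P}_2$, so $\nu_1 - \nu_2 = (\nu_1 - \nu_2) \sigma$. Since twins have equal weight, $\sigma \in 2 \Z E$. Hence $\nu_1 - \nu_2$ is divisible by every power of $2$, and $\nu_1 = \nu_2$. The two sequences therefore split cones of the same weights $q_1, \hdots, q_r$, counted with multiplicity.

Choose a partition $\mcal{B}$ of $B$ into cones which includes distinct cones $B_1, \hdots, B_r$ of weights $q_1, \hdots, q_r$. Let $\mcal{B}'$ be the result of splitting each $B_l$ once. Starting from $\mcal{P}_i \cup \mcal{B}$, take the last cone to have been split and transpose it with an unused $B_l$ of the same weight. This carries the partition, by prefix maps, to the one in which the last splitting is undone and $B_l$ is split instead. Repeating, we obtain a product $d_i$ of transpositions which carries $\mcal{P}_i \cup \mcal{B}$ to $\mcal{P}_0 \cup \mcal{B}'$ by prefix maps. Then $d_1^{-1} g \, d_2$ permutes the cones of $\mcal{P}_0 \cup \mcal{B}'$ by weight-preserving prefix maps, so it too is a product of transpositions.
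\end{proof}

The main result of this section is the following.

\begin{lemma}\label{lem:absorb}
Let $s \in S$. There exists $k \in N$ with the following property. For every $x \in N$, there exist $g_1, \hdots, g_r \in N$ and signs $\ve_1, \hdots, \ve_r$ such that
$$x = \prod_{i = 1}^r g_i \, \widehat{s}^{\,n} k^{\ve_i j} \, \widehat{s}^{\,-n} g_i^{-1} \qquad \text{for all } n, j \geq 1.$$
\end{lemma}

\begin{proof}
Write $b = \overline{s}$ and $W = bX$. By the last family of rows in Proposition \ref{prop:lifts}, $W \widehat{s} \subset W$. Let $k \in N$ have the rows
$$(b'0, \, b'), \qquad (b' a, \, b a) \ \text{ for } a \neq 0, \qquad (b, \, b0),$$
and fix all other points. For $j \geq 1$, the set $W k^j = b 0^j X$ is disjoint from $W$. Hence $\kappa = \widehat{s}^{\,n} k^j \, \widehat{s}^{\,-n}$ satisfies $W \kappa \cap W = \emptyset$ for all $n, j \geq 1$.

The elements $x$ admitting an expression as in the statement form a normal subgroup $N_0$ of $N$. Suppose $h_1, h_2 \in N$ are supported in $W$. Then $\kappa^{-1} h_1^{-1} \kappa$ is supported in $W\kappa$, and so commutes with both. Therefore
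$$[h_1, h_2] = [h_1 \kappa^{-1} h_1^{-1} \kappa, \, h_2] = \kappa^{-1} \cdot h_1 \kappa h_1^{-1} \cdot h_2^{-1} h_1 \kappa^{-1} h_1^{-1} h_2 \cdot h_2^{-1} \kappa h_2$$
for all $n, j \geq 1$, and $[h_1, h_2] \in N_0$.

By Proposition \ref{prop:transpositions}, it remains to show that each transposition $(\alpha \; \beta)$ lies in $N_0$. Since $(\alpha \; \beta) = \prod_{a \in A} (\alpha a \; \beta a)$, we may suppose that $\alpha$ and $\beta$ have length at least $2$, so that their cones do not cover $W$. Grouping the factors by twin pairs, it suffices to treat $(\alpha a_1 \; \beta a_1)(\alpha a_2 \; \beta a_2)$ for twins $a_1, a_2$. This element permutes four cones of equal weight. Choose four disjoint cones of that weight in $W$ which miss the cones of $\alpha$ and $\beta$. Conjugating by four transpositions gives a double transposition of the new cones. This is a commutator in the symmetric group upon those cones, which is supported in $W$. Hence it lies in $N_0$.
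\end{proof}

\section{Guessing lifts}

Throughout this section, $\mcal{Q} = \langle \Sigma \mid \mcal{R} \rangle$ is a marked presentation with $z \neq 1$ in $Q$. For a group $H$, we write $H \wr \Z = (\bigoplus_{\Z} H) \rtimes \langle \tau \rangle$. We identify $H$ with coordinate $0$ of the base group, so that $\tau^p H \tau^{-p}$ is coordinate $p$. The \emph{coordinates} of an element $f \tau^q$, with $f$ in the base group, are those of $f$.

Let $F$ be the free group on $\Sigma \setminus \{z\}$, and let $\langle z \rangle$ have order $2$. There are natural surjections
$$\Omega = (F \times \langle z \rangle) \wr \Z \xrightarrow{\ \psi\ } Q \wr \Z \longrightarrow E = (Q / \langle z \rangle) \wr \Z.$$
The subgroup $M = \bigoplus_{\Z} \langle z \rangle$ is normal in $\Omega$. Since $z \neq 1$ in $Q$, the map $\psi$ identifies $M$ with the kernel of $Q \wr \Z \rightarrow E$.

Let $S$ consist of the letters of $\Sigma \cup \{\tau\}$ and their formal inverses, and apply Section \ref{sec:weights} to the natural map $c: S \rightarrow E$. The weights lift to a monoid homomorphism $\widetilde{c}: A^* \rightarrow \Omega$, which kills $0$ and $1$ and sends both $s$ and $s'$ to the element of $\Omega$ named by $s$.

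\begin{definition}[The fibre product]
Let
$$\mcal{G} = \{(g, e) \in L \times (Q \wr \Z) : \phi(g) \text{ is the image of } e \text{ in } E\}.$$
The kernel of the projection $\mcal{G} \rightarrow L$ is $1 \times M$, which we also denote by $M$.
\end{definition}

\begin{proposition}\label{prop:lamp}
Let $\mcal{K} \subset S^*$ be the set of words representing an element of $\Omega$ which has some coordinate equal to $z$. Then $\mcal{K}$ is context-free.
\end{proposition}

\begin{proof}
This is the method of \cite{hrrt}. A pushdown automaton guesses $p \in \Z$ and computes coordinate $p$. The bottom of its stack holds a reduced word in $F$, initially empty. Above this, in separate symbols, is a signed counter holding $p$ minus the exponent sum of $\tau$ read so far. The letters $\tau^{\pm 1}$ update the counter. Other letters are ignored unless the counter is zero. In that case the reduced word is exposed, and the automaton updates either this word or the parity of $z$, which it keeps in its state. At the end it discards the counter, and accepts if the reduced word is empty and the parity is odd.
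\end{proof}

\begin{lemma}\label{lem:cocf}
Every finitely generated subgroup of $\mcal{G}$ is co-context-free.
\end{lemma}

\begin{proof}
Let $\Delta \subset \mcal{G}$ be a finite symmetric set. For each $\delta = (g, e) \in \Delta$, fix a table for $g$. For each row $(\alpha, \beta)$, the element $\widetilde{c}(\alpha) \widetilde{c}(\beta)^{-1}$ has the same image in $E$ as $e$. Hence there is a unique $\mu \in M$ with
$$\psi\big(\widetilde{c}(\alpha) \, \widetilde{c}(\beta)^{-1} \mu\big) = e.$$
Let $J(\delta) \subset \Omega$ be the finite set of the elements $\widetilde{c}(\alpha) \widetilde{c}(\beta)^{-1} \mu$ obtained in this way.

Let $\mcal{L}_1 \subset \Delta^*$ be the set of words with non-trivial image in $L$. This is context-free, since $L$ embeds into $V$ and $V$ is co-context-free \cite{ls}. Let $\mcal{L}_2$ be the set of words $\delta_1 \hdots \delta_n$ for which there exist $y_i \in J(\delta_i)$ such that $y_1 \hdots y_n$ has some coordinate equal to $z$. Choosing a word in $S^*$ for each element of each $J(\delta)$ exhibits $\mcal{L}_2$ as a homomorphic image of a homomorphic preimage of $\mcal{K}$. So $\mcal{L}_2$ is context-free by Proposition \ref{prop:lamp}. We claim that the co-word problem is $\mcal{L}_1 \cup \mcal{L}_2$. Write $\delta_i = (g_i, e_i)$.

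Words in $\mcal{L}_1$ are certainly non-trivial. For \emph{any} choice of $y_i \in J(\delta_i)$, we have $\psi(y_1 \hdots y_n) = e_1 \hdots e_n$. Thus, for a word in $\mcal{L}_2$, some coordinate of $e_1 \hdots e_n$ equals $z \neq 1$, and the word is non-trivial.

Conversely, suppose that $\delta_1 \hdots \delta_n$ is non-trivial and not in $\mcal{L}_1$. Then $g_1 \hdots g_n = 1$ and $e_1 \hdots e_n \neq 1$. Take a sufficiently long word $\gamma_0$ not beginning with $0$, and follow its cone. We obtain words $\gamma_i$ and $\chi_i$, and rows $(\alpha_i, \beta_i)$ of the chosen tables for the $g_i$, such that
$$\gamma_{i-1} = \alpha_i \chi_i, \qquad \gamma_i = \beta_i \chi_i.$$
Since $g_1 \hdots g_n = 1$ sends $\gamma_0 \eta$ to $\gamma_n \eta$ for all $\eta$, we have $\gamma_n = \gamma_0$. Therefore
$$\prod_{i = 1}^n \widetilde{c}(\alpha_i) \, \widetilde{c}(\beta_i)^{-1} = \prod_{i = 1}^n \widetilde{c}(\gamma_{i-1}) \, \widetilde{c}(\gamma_i)^{-1} = 1 \quad \text{in } \Omega.$$
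Let $y_i \in J(\delta_i)$ be the element given by the row $(\alpha_i, \beta_i)$. As $M$ is normal in $\Omega$, it follows that $y_1 \hdots y_n \in M$. This product is non-trivial, since its image under $\psi$ is $e_1 \hdots e_n$. Hence one of its coordinates is $z$, and the word lies in $\mcal{L}_2$.
\end{proof}

\begin{lemma}\label{lem:exists}
There exists a co-context-free group $G(\mcal{Q})$ containing a realisation of $\mcal{Q}$, such that the $m_p$ generate an infinite normal elementary abelian $2$-subgroup $M$ and $G(\mcal{Q})/M$ embeds into $V$.
\end{lemma}

\begin{proof}
Let $k_0 \in N$ be given by Lemma \ref{lem:absorb} for $s = \tau$. Define elements of $\mcal{G}$ by
$$t = (\widehat{\tau}, \tau), \qquad k = (k_0, 1), \qquad m = \theta(z) = (1, z), \qquad \theta(s) = (\widehat{s}, s) \ \text{ for } s \in \Sigma \setminus \{z\}.$$
The $m_p$ are the standard generators of $M$. Since $z$ is central in $Q$, they commute with every element of $\mcal{G}$ whose second entry lies in the base group. In particular, $(t, k, m)$ is a frame, and $C$ contains $N \times 1$ and the image of $\theta$.

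For $\rho \in \mcal{R}$, the second entry of $\theta(\rho)$ is trivial, so $\theta(\rho) \in N \times 1$. By Lemma \ref{lem:absorb}, $\theta(\rho)$ satisfies an identity \eqref{eq:absorbed} with all $g_i \in N \times 1$. Let $G(\mcal{Q})$ be generated by $t$, $k$, $\theta(\Sigma)$ and the finitely many $g_i$ used for the relators. It is co-context-free by Lemma \ref{lem:cocf}, and $G(\mcal{Q})/M$ embeds into $L$.
\end{proof}

\section{Realisations in $V$}

We now show that a realisation in $V$ forces $Q$ itself to act.

\begin{lemma}\label{lem:inV}
If a marked presentation $\mcal{Q}$ has a realisation in $V$, then there exists a homomorphism $Q \rightarrow V$ which does not kill $z$.
\end{lemma}

\begin{proof}
The $m_p$ with $p < 0$ generate an infinite elementary abelian $2$-group. This group commutes with $k$, so it permutes the finitely many attractors of $k$. Hence it contains an involution $\mu$ which fixes all of them. Let $Y$ be the non-empty set of points moved by $\mu$.

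The set $Y$ is open, and we claim that it is also closed. Near a fixed point, $\mu$ is a prefix map $\alpha \eta \mapsto \beta \eta$ in which one of $\alpha, \beta$ is a prefix of the other. As $\mu$ has finite order, $\alpha = \beta$. So the fixed set of $\mu$ is open, as claimed.

Since $C$ centralises $\mu$, it preserves $Y$. Restricting to $Y$ and extending by the identity therefore defines a homomorphism $\pi: C \rightarrow V$. The set $Y$ is closed, $k$-invariant and contains no attractor of $k$. By Proposition \ref{prop:attractors}, $\pi(k^j) = 1$ for some $j \geq 1$. On the other hand $\pi(\mu) \neq 1$, so $\pi(m_p) \neq 1$ for some $p < 0$.

Recall that $t$ normalises $C$. For $\rho \in \mcal{R}$, apply \eqref{eq:absorbed} to $\theta(\rho)$ with this $j$ and with $n = -p$. We obtain
$$t^p \, \theta(\rho) \, t^{-p} = \prod_{i = 1}^r (t^p g_i t^{-p}) \, k^{\ve_i j} \, (t^p g_i t^{-p})^{-1} \in \ker \pi.$$
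Thus $x \mapsto \pi(t^p \, \theta(x) \, t^{-p})$ descends to a homomorphism $Q \rightarrow V$, which sends $z$ to $\pi(m_p) \neq 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider the marked presentation
$$\mcal{Q} = \langle a, b, u, z \mid z^2 = 1, \ z \text{ central}, \ b^{-1} a b = a^2, \ u^{-1} a u = a z \rangle.$$
The group $Q$ is the HNN extension of $BS(1,2) \times \Z/2\Z$ along the automorphism of $\langle a \rangle \times \langle z \rangle$ which sends $a$ to $az$ and fixes $z$. Hence $z \neq 1$ in $Q$. Let $G = G(\mcal{Q})$ and $M$ be as in Lemma \ref{lem:exists}.

Every homomorphism $Q \rightarrow V$ kills $z$. Indeed, the image of $a$ has finite order $\ell$ by Proposition \ref{prop:bs}, and $\ell$ is odd because $a$ is conjugate to $a^2$. Since $az$ is conjugate to $a$, the image of $(az)^\ell = a^\ell z$ is trivial, and hence so is that of $z$. By Lemma \ref{lem:inV}, $\mcal{Q}$ has no realisation in $V$.

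It follows that every homomorphism $G \rightarrow V$ identifies two of the $m_p$. Conjugating by powers of $t$, we see that the images of the $m_p$ are then periodic in $p$. So the image of $M$ is finite, and in particular the homomorphism is not injective.
\end{proof}

\section{Pumping frames}

For an arbitrary co-context-free group no dynamics is available, and we use stratified sets instead.

\begin{lemma}\label{lem:pump}
Let $(t, k, m)$ be a frame in a co-context-free group. Then $m$ is not absorbed.
\end{lemma}

\begin{proof}
Suppose that $m$ satisfies \eqref{eq:absorbed}, with data $g_1, \hdots, g_r$ and $\ve_1, \hdots, \ve_r$. We build a family of non-trivial words, and pump one of them to a trivial word.

\smallskip
\noindent\emph{Step 1: the words.} A \emph{block} is an expression
$$B = t^{x_1} k^{x_2} t^{-x_3} \, m \, t^{x_4} k^{-x_5} t^{-x_6} \, m.$$
Since $k \in C$, if $x_1 = x_6 = n$, $x_3 = x_4 = n + p$ and $x_2 = x_5 + a$, then
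\begin{equation}\label{eq:block}
B = t^n k^a t^{-n} \cdot m_{-p} \, m_0.
\end{equation}
Consider the expression
$$w = P \, t^{-y_1} \, P \, t^{y_2}, \qquad \text{where} \quad P = m \prod_{i = 1}^r g_i \, B B B \, g_i^{-1},$$
in which each of the $6r$ occurrences of $B$ has its own six variables. Thus $w$ has $D = 36r + 2$ variables, which we order from left to right. Write $\be_1^B, \hdots, \be_6^B \in \Z^D$ for the basis vectors belonging to a block $B$, and let $\bff^B = \be_3^B + \be_4^B$.

Let $\mcal{T} \subset \N^D$ be the set of vectors at which $w \neq 1$. By Proposition \ref{prop:ginsburg}, $\mcal{T}$ is a finite union of stratified linear sets. Choose $d \geq 1$ such that
\begin{equation}\label{eq:index}
d \, (\Q \Pi \cap \Z^D) \subset \Z \Pi
\end{equation}
whenever $\Pi$ is a subset of the periods of one of these linear sets.

Call a vector \emph{standard} if $y_1 = y_2 = d$, all the variables $x_1, x_3, x_4, x_6$ of all blocks share one value $n \geq 1$, and $x_2 = x_5$ within each block. At a standard vector every block is trivial, and $w = m_0 \, m_{-d} \neq 1$. So standard vectors lie in $\mcal{T}$. They depend upon $6r + 1$ parameters, with corresponding directions
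$$\nu = \sum_B \big(\be_1^B + \be_3^B + \be_4^B + \be_6^B\big) \qquad \text{and} \qquad \be_2^B + \be_5^B \ \text{ for each block } B.$$

\smallskip
\noindent\emph{Step 2: the available moves.} For $s \geq 1$, let $v(s)$ be the standard vector with parameters $s, s^2, \hdots, s^{6r+1}$. Passing to an infinite set of values of $s$, we may suppose that all $v(s)$ lie in one of our linear sets. Write each in terms of the periods of this set. Passing to a further infinite subset, we may suppose that the coefficient of each period is either constant or tends to infinity. Let $\Pi$ be the set of periods of the second kind, and let $\Lambda = \Q \Pi$. Then:
\begin{enumerate}[label = (\roman*)]
\item for each $u \in \Z \Pi$, we have $v(s) + u \in \mcal{T}$ for all large $s$ in our set;
\item $\Lambda$ contains $\nu$ and every $\be_2^B + \be_5^B$.
\end{enumerate}
For (ii), note that a linear functional vanishing on $\Lambda$ is constant along infinitely many $v(s)$. As a polynomial in $s$ it is then constant, so it vanishes on all $6r + 1$ directions.

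\smallskip
\noindent\emph{Step 3: moves within a block.} We claim that for each block $B$,
\begin{equation}\label{eq:dichotomy}
\be_2^B \in \Lambda \qquad \text{or} \qquad \bff^B + \lambda_B \, \be_2^B \in \Lambda \ \text{ for some } \lambda_B \in \Q.
\end{equation}
Form a graph upon the $D$ variables, joining two of them if they form the support of a period in $\Pi$. Every period is supported within one component, so $\Lambda$ is closed under projection to the variables of any component. Also, if two variables lie in the same component, then their basis vectors are rational multiples of one another modulo $\Lambda$.

Suppose $\be_2^B \notin \Lambda$. By (ii), the variables $x_2$ and $x_5$ of $B$ lie in one component $\Gamma$. No other component has an edge with exactly one end strictly between $x_2$ and $x_5$. Indeed, such an edge would cross an edge of a path from $x_2$ to $x_5$ in $\Gamma$, contrary to stratification. Hence those of $x_3, x_4$ which are not in $\Gamma$ form a union of components. Projecting $\nu$ to this union shows that the sum of their basis vectors lies in $\Lambda$. Those of $x_3, x_4$ which are in $\Gamma$ have basis vectors in $\Q \be_2^B + \Lambda$. Adding these, we obtain \eqref{eq:dichotomy}.

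\smallskip
\noindent\emph{Step 4: reaching a trivial word.} Suppose first that $\bff^B \in \Lambda$ for some block $B$. By \eqref{eq:index}, $\pm d \, \bff^B \in \Z \Pi$. If $B$ lies in the first copy of $P$, add $d \, \bff^B$ to $v(s)$. If it lies in the second, add $-d \, \bff^B$. By \eqref{eq:block}, and since the $g_i$ lie in $C$, either move multiplies $w$ by $m_0 \, m_{-d}$. Thus $w$ becomes trivial, contradicting (i).

Suppose now that no $\bff^B$ lies in $\Lambda$. To each triple $BBB$ of consecutive blocks in $w$ we assign a vector $u \in \Lambda$. If some block $B$ of the triple has $\be_2^B \in \Lambda$, let $u = \be_2^B$. Otherwise \eqref{eq:dichotomy} provides three non-zero numbers $\lambda_B$. Two of them, say $\lambda_B$ and $\lambda_{B'}$, have the same sign, and we let
$$u = \frac{\bff^B + \lambda_B \, \be_2^B + \bff^{B'} + \lambda_{B'} \, \be_2^{B'}}{\lambda_B + \lambda_{B'}}.$$
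Let $a$ be an integer with $a u \in \Z^D$. By \eqref{eq:block}, adding $a u$ to a standard vector changes the product of the triple from $1$ to $t^n k^a t^{-n}$. Here, in the second case, the two factors $m_{-p} \, m_0$ are equal and cancel.

Choose $j \geq 1$ such that $j u \in \Z \Pi$ for all $2r$ triples. For the $i$th triple of each copy of $P$, add $\ve_i j u$ to $v(s)$. Each copy of $P$ becomes
$$m \prod_{i = 1}^r g_i \, t^n k^{\ve_i j} t^{-n} g_i^{-1} = m^2 = 1.$$
As $y_1 = y_2$, the word $w$ becomes trivial. This again contradicts (i).
\end{proof}

\begin{proposition}\label{prop:iff}
A marked presentation $\mcal{Q}$ has a realisation in some co-context-free group if and only if $z \neq 1$ in $Q$.
\end{proposition}

\begin{proof}
One direction is Lemma \ref{lem:exists}. If $z = 1$ in $Q$, then $z$ lies in the normal closure of $\mcal{R}$. The absorbed elements form a normal subgroup of $C$, so in any realisation $m = \theta(z)$ is absorbed. By Lemma \ref{lem:pump}, the ambient group is not co-context-free.
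\end{proof}

\section{Applications}

We begin by observing that realisations can be found by a search.

\begin{proposition}\label{prop:search}
There is an algorithm which, given a marked presentation $\mcal{Q}$ and a context-free grammar for the co-word problem of a group $U$, halts if and only if $\mcal{Q}$ has a realisation in $U$.
\end{proposition}

\begin{proof}
Enumerate all choices of words for $t$, $k$ and the $\theta(s)$, with $m = \theta(z)$, together with words $g_i$ and signs $\ve_i$ for each relator. Such a choice gives a realisation, with these witnesses for absorption, exactly when:
\begin{enumerate}[label = (\roman*)]
\item $m^2 = 1$, and $t^p m t^{-p} m \neq 1$ for all $p \geq 1$;
\item $[t^p m t^{-p}, x] = [t^{-p} m t^p, x] = 1$ for all $p \geq 0$, whenever $x$ is $k$, some $\theta(s)$ or some $g_i$;
\item each $\theta(\rho)$ satisfies its identity \eqref{eq:absorbed} for all $n, j \geq 1$.
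\end{enumerate}
Each of these finitely many conditions says that a set $\mcal{T}$ as in Proposition \ref{prop:ginsburg} contains all, or none, of the vectors satisfying certain linear constraints. It is therefore a computable sentence of Presburger arithmetic, and its truth is decidable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
It suffices to prove the second assertion. Fix a finitely presented group $H$ with unsolvable word problem \cite[Chapter IV]{lyndon}. For a word $w$ in its generators, let $\mcal{Q}_w$ be the marked presentation obtained by adjoining generators $x, u, z$ and the relations
$$z^2 = 1, \qquad z \text{ central}, \qquad u^{-1} [w, x] \, u = [w, x] \, z.$$
If $w = 1$ in $H$, then $z = 1$ in $Q_w$. Otherwise $[w, x]$ has infinite order in $H * \langle x \rangle$. In that case $Q_w$ is an HNN extension of $(H * \langle x \rangle) \times \Z/2\Z$, and $z \neq 1$.

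Suppose that every co-context-free group embeds into some $U_i$. By Proposition \ref{prop:iff}, $w \neq 1$ in $H$ if and only if $\mcal{Q}_w$ has a realisation in some $U_i$. Running the algorithm of Proposition \ref{prop:search} for all $i$ in parallel, we may enumerate the non-trivial words of $H$. The trivial words are also recursively enumerable, so $H$ has solvable word problem, a contradiction.
\end{proof}

The proof shows that the group in Theorem \ref{thm:universal} may be taken to be some $G(\mcal{Q}_w)$, and so an extension of a subgroup of $V$ by an elementary abelian $2$-group. Taking $U = V$ also gives a second disproof of Lehnert's conjecture, which uses no dynamics.

\begin{proof}[Proof of Theorem \ref{thm:cores}]
Let $G_*$ be a context-free subgroup of $G$. By \cite[Theorem 1]{jaspars}, $G_*$ is the preimage of the stabiliser of $0^\omega$ under some homomorphism $G \rightarrow V$. The kernel of this homomorphism lies in the core of $G_*$, and meets $M$ in a subgroup of finite index by Theorem \ref{thm:main}. As $M$ is infinite, the cores of finitely many context-free subgroups cannot intersect trivially. The last assertion now follows from \cite[Theorem 3]{jaspars}.
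\end{proof}

\begin{remark}
Jaspars' theorem provides a context-free membership problem of which all others are pullbacks under group homomorphisms. Theorem \ref{thm:universal} says that no co-context-free word problem has the corresponding property. Our groups have torsion, and we do not claim that they are finitely presented. We do not know whether Lehnert's conjecture holds for finitely presented groups, or for torsion-free groups.
\end{remark}

\end{document}
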